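# Local algorithms on regular trees reach exactly the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which reversible Markov chains on a regular tree are weak limits of factors of IID, that is, which can be simulated by local algorithms to arbitrary local accuracy. A chain is such a limit if and only if every noisy version of it is non-reconstructible. This gives the exact threshold for the Potts and hard-core models at every degree. In particular, beyond the reconstruction threshold these models are not factors of IID, even below the Kesten–Stigum bound. Both directions rest on a quantitative version of the two-replica zero–one law of Jiang and Lang.

## 1. Introduction

Let $T$ be the $(d+1)$-regular tree, $d\ge2$, with root $o$. A *factor of IID* (FIID) is a measurable $\mathrm{Aut}(T)$-equivariant function of IID vertex labels. Fix a finite alphabet $A$, and let $\mathcal W$ be the weak closure of the set of FIID laws on $A^{T}$. It is also the closure of the laws of finite-radius factors, or *local algorithms*.

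Let $M$ be a stochastic matrix on $A$, reversible with respect to a positive probability vector $\pi$. Zero entries are allowed. Let $\mu_M$ be the stationary $T$-indexed Markov chain. Call $M$ *reconstructible* if the conditional law of $\sigma_o$, given the spins at distance $R$, does not converge in probability to $\pi$ as $R\to\infty$. Let $\Pi$ be the matrix whose rows all equal $\pi$, and put
$$M_s=sM+(1-s)\Pi .$$

**Theorem 1.** $\mu_M\in\mathcal W$ if and only if $M_s$ is non-reconstructible for every $s\in[0,1)$.

The free $q$-state Potts measure has $\pi$ uniform and $M=\lambda I+(1-\lambda)\Pi$, where $-1/(q-1)\le\lambda\le1$. The non-reconstructible values of $\lambda$ form an interval. Call its endpoints $\lambda_-$ and $\lambda_+$.

**Corollary 2.** For all $q,d\ge2$, the free Potts measure lies in $\mathcal W$ if and only if $\lambda_-\le\lambda\le\lambda_+$. In particular, it is not an FIID outside this interval.

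Sly [19] proved that $\lambda_+<d^{-1/2}$ for $q\ge5$. For these $q$, local algorithms therefore fail strictly before the Kesten–Stigum bound.

The hard-core chain has $A=\{0,1\}$, $M(0,1)=z\in(0,1)$ and $M(1,1)=0$. Its fugacity is $z(1-z)^{-d-1}$. Let $z_c$ be the supremum of the non-reconstructible values of $z$.

**Corollary 3.** For all $d\ge2$, the hard-core chain lies in $\mathcal W$ if and only if $z\le z_c$.

### Previous results

The problem of deciding which tree-indexed chains come from IID was posed by Lyons [14] for the Ising model, and is stated in general by Backhausz, Gerencsér and Harangi [1]. The main known obstructions are the following.

* **Correlations.** Sly (see [14]) showed that the Ising chain is not an FIID when $d\lambda^2>1$. The correlation bound of Backhausz, Szegedy and Virág [3] excludes from $\mathcal W$ every chain whose second eigenvalue satisfies $d\lambda^2>1$.
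* **Entropy.** The inequalities of [6, 2, 1] exclude further chains, but do not locate a threshold.
* **Overlaps.** Gamarnik and Sudan [8] and Rahman and Virág [17] bound the density of FIID independent sets. The latter bound is sharp to first order as $d\to\infty$.

On the positive side, a percolation construction gives the ferromagnetic Potts chain as an FIID for $\lambda\le1/d$ (see [14] for $q=2$). Nam, Sly and Zhang [16] reached $\lambda\le c/\sqrt d$ for the Ising model at large degree.

The reconstruction threshold is predicted to be the dynamical threshold on sparse random graphs [15]. Recent rigorous results on this prediction are asymptotic. Galanis and Zhang [7] sample colourings down to the leading order of the threshold at large degree. Zhou, Shutty, Sellke and Jordan [20] rule out stable samplers for $k$-spin glasses beyond $1+\epsilon$ times the threshold for large $k$, and leave the exact threshold open. Those papers treat other graph ensembles and other classes of algorithms.

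Theorem 1 is exact, in both directions, for every degree and every reversible chain. It neither requires nor supplies a formula for the reconstruction threshold. Its positive half produces weak limits of factors; we do not claim exact factors there.

### Method

Jiang and Lang [12] proved that the free Potts state is either extremal or has an atomless extremal decomposition. They encode a pure state by its likelihood-ratio messages and compare two independent replicas. Agreement is inherited along the tree, which leads to an inequality $x\le x^d$ and hence to a zero–one law.

We prove a metric version for *coupled* replicas, Proposition 5. Roughly, two stable FIID solutions of the message recursion either coincide or stay a fixed distance apart. Above the threshold this contradicts the continuous interpolation obtained by resampling labels. Below the threshold it isolates the Markov chain among the Gibbs measures in $\mathcal W$, and we can then follow the chain from $s=0$ to $s=1$.

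Label interpolation comes from [8]. The principle that stable algorithms cannot find stable optima appears in Huang and Sellke [11]. Lemma 8 adapts Holley's free-energy argument [10], in the finite-graph form due to Shriver [18].

## 2. Preliminaries

A directed edge $e=(u,v)$ has *tail* $u$ and *head* $v$. Its *children* are the $d$ edges $(x,u)$ with $x\ne v$; we write $f\prec e$ when $f$ is a child of $e$. Let $T_e$ be the component of $u$ after deleting $uv$. A *descending path* is a sequence $e_0\succ e_1\succ\dots\succ e_j$, and $e_j$ is then a descendant of $e_0$ at depth $j$.

For an invariant field $X$ on directed edges, put $\|X\|=(\mathbb E|X_e|^2)^{1/2}$. We use the mass transport principle for vertices and for directed edges: in an invariant nonnegative transport, the expected mass sent equals the expected mass received.

### Messages

Let $\mathcal P=\{y\in(0,\infty)^A:\pi(y)=1\}$, with the norm $|\cdot|$ of $L^2(\pi)$. For a positive matrix $N$, define
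$$\Psi_N(y_1,\dots,y_d)=\frac{N(y_1\cdots y_d)}{\pi\big(N(y_1\cdots y_d)\big)},$$
where products are pointwise. Given spins $\sigma$, define messages in $\mathcal P$ by
$$m^0_{(u,v)}\propto N(\cdot,\sigma_u),\qquad m_e^{R+1}=\Psi_N(m^R_f:f\prec e).\tag{1}$$
They lie in a compact convex subset of $\mathcal P$. On that set, the Hilbert metric
$$d_H(y,y')=\max\log(y/y')-\min\log(y/y')$$
is comparable to $|y-y'|$. Birkhoff's theorem [4] says that a positive matrix strictly contracts $d_H$. So for some $\kappa<1$,
$$d_H\big(\Psi_N(y_1,\dots,y_d),\Psi_N(y'_1,\dots,y'_d)\big)\le\kappa\sum_i d_H(y_i,y'_i).\tag{2}$$
All these bounds are locally uniform in $N$.

Suppose $N=M_s$ with $s<1$, and $\sigma\sim\mu_N$. Then $\pi(a)m_e^R(a)$ is the probability that $\sigma_v=a$, given the spins of $T_e$ at distance $R$ from $u$. By the Markov property, $m_e^R$ is a backward martingale. Its limit $m_e$ equals $\mathbf 1$ almost surely if and only if $N$ is non-reconstructible.

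### Sparse factors

A *partial orientation* is a set $O$ of directed edges, containing no edge together with its reverse, such that each vertex is the tail of at most one edge of $O$. An edge is *reversed* if its reverse lies in $O$. It is *oriented* if it lies in $O$ or is reversed. The out-degree bound gives:

**(O)** Every edge has at most one parent in $O$ and at most one reversed child. In a descending path of oriented edges, an initial segment is reversed and all remaining edges lie in $O$.

**Lemma 4.** Let the vertex set $S$ be a factor of IID labels $Z$, with $\mathbb P(o\in S)\le\eta<1/2$. There is a partial orientation, a factor of $Z$ and additional IID labels, such that every edge with both ends in $S$ satisfies
$$\mathbb P(\text{the edge is not oriented}\mid Z)\le C_d/\log(1/\eta).$$

*Proof.* We use the edge–vertex inequality [6, 2]: a finite-valued FIID $X$ satisfies $\frac{d+1}2H(X_u,X_v)\ge d\,H(X_u)$ for neighbours $u,v$. Equivalently, $I(X_u;X_v)\le\frac2{d+1}H(X_u)$.

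Apply it to the indicator of an FIID set with density $\alpha\in(0,\eta]$ and average induced degree $\bar d\ge2$. Put $p=\alpha\bar d/(d+1)$. Then $I(X_u;X_v)\ge p\log(p/\alpha^2)-p$ and $H(X_u)\le\alpha\log(e/\alpha)$. Hence
$$\bar d\le2+C/\log(1/\eta).\tag{3}$$

Let $r=\lfloor c_d\log(1/\eta)\rfloor$ with $c_d$ small. We may assume $r\ge2$, since otherwise the claim is trivial for large $C_d$. A *thread* of a graph is a path of $r$ edges whose interior vertices have degree two.

Start from the graph induced on $S$ and delete edges in rounds. In each round every vertex tosses a fresh coin. It is *active* if it gets heads and all other vertices within distance $2r$ get tails.

* An active leaf deletes its edge and orients it away from itself.
* Any other active vertex that is an endpoint of a thread deletes one such thread, chosen at random. One uniformly chosen edge of the thread is left unoriented, and the others are oriented away from that edge.

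A vertex becomes isolated when it acquires an outgoing edge, so this defines a partial orientation. The uniform choices do not affect the deletions. Given $Z$ and the deletions, each deleted edge is therefore unoriented with probability at most $1/r$.

Every vertex is active infinitely often, so the graph of never-deleted edges has no leaves and no threads. Suppose it is nonempty with positive probability. Each of its degree-two vertices lies on a path of fewer than $r$ edges between two consecutive vertices of degree at least three. Let it send mass $1/2$ to each of them. A vertex of degree $k\ge3$ receives at most $rk\le3r(k-2)$. By mass transport, the average degree is at least $2+1/(3r+1)$. This contradicts (3) when $c_d$ is small. ∎

## 3. A gap law for replicas

Let $Y,Y'$ be independent families of IID vertex labels. Let $D_e$ be a factor of $(Y,Y')$ with values in a Euclidean space. For $f\prec e$, let $J(e,f)$ be a linear map on that space which is a factor of $Y$ alone. In the applications, $D$ is a difference of messages and $J$ is the Jacobian of the recursion.

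Fix $\gamma>0$. For a descending path $e=e_0\succ\dots\succ e_j=w$, set
$$J_j(e,w)=\prod_{i=0}^{j-1}J(e_i,e_{i+1}),\qquad K_j(e,w)=\sup_{\|E_i\|\le\gamma}\Big\|\prod_{i=0}^{j-1}\big(J(e_i,e_{i+1})+E_i\big)\Big\|,$$
using operator norms. Both are zero for all other pairs $(e,w)$. Kernels act by $(KX)_e=\sum_wK(e,w)X_w$. Define
$$\chi_j(e)=\sum_wK_j(e,w)^2+\sum_wK_j(w,e)^2 .$$

**Proposition 5.** Fix $d$, $C_0\ge1$, $\kappa<1$, $\gamma,c>0$ and constants $(C_k)_{k\ge1}$. There is $\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, the following cannot all hold.

**(A)** $|D_e|\le C_0$, $\|J(e,f)\|\le C_0$, $\|D\|=\varepsilon$, and $\|D-\mathbb E[D\mid Y]\|\ge\varepsilon/2$.

**(B)** There is a factor $x$ of $(Y,Y')$ with $|D_e|/C_0\le x_e\le C_0|D_e|$ such that, with probability at least $1-\varepsilon^{10}$,
$$\Big|D_e-\sum_{f\prec e}J(e,f)D_f\Big|\le C_0\Big(\sum_{f\prec e}|D_f|^2+\varepsilon^2\Big),\qquad x_e\le\kappa\sum_{f\prec e}x_f+C_0\varepsilon^2.\tag{4}$$

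**(C)** $\mathbb E\chi_j(e)^k\le C_k\exp(-2cjk)$ for all integers $0\le j\le1/\varepsilon$ and $1\le k\le1/\varepsilon$.

*Proof.* Assume (A)–(C). Put
$$n=\lfloor a_0\log(1/\varepsilon)\rfloor,\qquad\Lambda=\exp(cn/4),\qquad\beta_j=(j+1)\sqrt d\,\Lambda\exp(-cj).$$
Constants $C$ depend only on the fixed data, not on $a_0$ or $\varepsilon$. We choose $a_0>0$ so small that each of the finitely many expressions $C^n$ below is at most $\varepsilon^{-1/10}$. Step 4 imposes one more upper bound on $a_0$. We then take $\varepsilon$ small. Note that $\Lambda\beta_n\to0$ as $\varepsilon\to0$.

Call $e$ *good* if $\chi_j(e)\le\Lambda\exp(-2cj)$ for all $j\le n$. This depends only on $Y$. By (C) with a large fixed $k$, an edge fails to be good with probability at most $(n+1)C_k\Lambda^{-k}\le\varepsilon^{10}$.

Let $\mathcal G_e$ be the event that all descendants of $e$ at depths $0,\dots,2n$ are good and satisfy (4). Then $\mathbb P(\mathcal G_e^c)\le\varepsilon^9$.

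Let $S$ be the set of vertices within distance $3n$ of an edge with $|D_e|>\varepsilon^{3/4}$. Its density is at most $C^n\varepsilon^{1/2}\le\varepsilon^{1/4}$. Lemma 4 gives a partial orientation $O$ in which, given $(Y,Y')$, each edge within $S$ is unoriented with probability at most
$$\eta'=C/\log(1/\varepsilon).$$
In particular $n\eta'\le Ca_0$.

Let $\hat J_j$ and $\hat K_j$ be the restrictions of $J_j$ and $K_j$ to paths of good edges. Let $\hat K_j^S$ be the further restriction to paths whose vertices all lie in $S$.

**Step 1: operator bounds.** We claim that for $j\le n$ and every nonnegative factor $X$ of $(Y,Y')$,
$$\|\hat K_j\|_{\ell^2\to\ell^2}\le\beta_j\ \text{ almost surely},\qquad\|\hat K_j^SX\|\le2\beta_j\|X\|.\tag{5}$$
The argument is the path splitting behind Haagerup's inequality [9].

Take any partial orientation. Let $K_i^\downarrow$ be the restriction of $\hat K_i$ to paths whose edges, except possibly the last, are reversed. Define $K_i^\uparrow$ in the same way, with those edges lying in the orientation. By (O) and submultiplicativity, the restriction $K_j^{\rm or}$ of $\hat K_j$ to oriented paths satisfies
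$$K_j^{\rm or}\le\sum_{i=0}^jK_i^\downarrow K_{j-i}^\uparrow$$
entrywise.

Each column of $K_i^\uparrow$ has at most one nonzero entry, and each row of $K_i^\downarrow$ has at most $d$. By goodness, the squares in any row or column of either kernel sum to at most $\Lambda\exp(-2ci)$. Cauchy–Schwarz gives
$$(K_i^\uparrow X)_e^2\le\Lambda\exp(-2ci)\sum_{w:\,K_i^\uparrow(e,w)\ne0}X_w^2,\qquad(K_i^\downarrow X)_e^2\le d\sum_wK_i^\downarrow(e,w)^2X_w^2 .$$
Summing over $e$ shows that $K_j^{\rm or}$ has $\ell^2$ norm at most $\beta_j$. Orienting all of $T$ towards a fixed end gives the first claim.

For the invariant orientation $O$, take expectations and use mass transport instead of summing. This gives $\|K_j^{\rm or}X\|\le\beta_j\|X\|$. For small $a_0$ we have $(n+1)\eta'\le1/2$, so $\hat K_j^S\le2\,\mathbb E[K_j^{\rm or}\mid Y,Y']$. Jensen's inequality gives the second claim.

**Step 2: centred fields.** Put $\xi=D-\mathbb E[D\mid Y]$. We claim that
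$$\|\hat J_n\xi\|\le\beta_n\|\xi\|.\tag{6}$$
Conditionally on $Y$, take the orthogonal Hoeffding decomposition $\xi_e=\sum_I\xi_{e,I}$ in the independent labels $Y'$. Here $I$ ranges over the finite nonempty vertex sets. Distributing the weight of each term equally among the vertices of $I$, mass transport gives
$$(d+1)\|\xi\|^2=\sum_{I\ni o}\frac1{|I|}\,\mathbb E\sum_e|\xi_{e,I}|^2 .$$
The same identity holds for $\hat J_n\xi$. Since $\hat J_n$ depends only on $Y$, the $I$-component of $\hat J_n\xi$ is $\hat J_n\xi_{\cdot,I}$. Applying the $\ell^2$ bound in (5) for each $I$ proves (6).

**Step 3: expansion up to large disagreements.** Put $\delta=\gamma/C_0$ and $B=\{e:|D_e|>\delta\}$. Let $B'$ be the set of edges having a child in $B$.

Suppose (4) holds at $e\notin B'$. Splitting the quadratic error among the children, we can write
$$D_e=\sum_{f\prec e}\big(J(e,f)+E_f\big)D_f+r_e,\qquad\|E_f\|\le C_0|D_f|\le\gamma,\quad|r_e|\le C_0\varepsilon^2 .$$
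Iterate this, stopping at depth $n$ or at the first edge of $B'$. If (4) holds down to depth $n$ below $e$, we obtain
$$|D_e|\le(K_n|D|)_e+C_0\sum_{j<n}(K_j1_{B'})_e+C^n\varepsilon^2.\tag{7}$$

**Step 4: large disagreements are rare.** We show that $p_B=\mathbb P(e\in B)$ satisfies
$$p_B\le C(\beta_n^2\varepsilon^2+\varepsilon^9).\tag{8}$$
The reason is that a large disagreement must normally be inherited along many branches, and a sparse factor cannot branch that often.

Fix $\ell\ge1$ with $2\ell C_0^3\kappa^\ell\le\delta/3$, and put $\delta'=\delta/(3C_0^2d^\ell)$. If $e\in B$ and $\mathcal G_e$ holds, the second inequality in (4) gives
$$\delta<C_0^2\kappa^\ell\sum_{g\text{ at depth }\ell}|D_g|+C\varepsilon^2 .$$
So at least $2\ell+1$ of these edges $g$ have $|D_g|>\delta'$.

Call $e\in B$ *branching* if at least $2\ell+1$ of its depth-$\ell$ descendants have a descendant in $B$ at some depth in $\{0,\dots,n\}$. Suppose $e\in B$ is not branching and $\mathcal G_e$ holds. Then some $g$ with $|D_g|>\delta'$ has no such descendant. All paths involved lie in $S$, so (7) gives $(\hat K_n^S|D|)_g>\delta'/2$. By (5) and Markov's inequality,
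$$p_0:=\mathbb P(e\in B,\ e\text{ not branching})\le C\beta_n^2\varepsilon^2+\varepsilon^9 .$$

Call $e\in B$ *intact* if there are $2\ell+1$ oriented descending paths from $e$ that pass through distinct depth-$\ell$ edges and end in $B$. Given $(Y,Y')$, a branching edge fails to be intact with probability at most $(2\ell+1)(n+\ell+1)\eta'\le Ca_0$. Therefore
$$p_1:=\mathbb P(e\in B,\ e\text{ not intact})\le p_0+Ca_0\,p_B.\tag{9}$$

Let $\mathcal F\subset O$ consist of the edges of $B\cap O$ and all edges reached from them by following $O$ forwards. Put
$$X_v=(\mathrm{indeg}_{\mathcal F}(v)-1)_+,\qquad p_\uparrow=\mathbb P(e\in B\cap O).$$
The expected in-degree and out-degree of $\mathcal F$ agree. A vertex with an outgoing but no incoming $\mathcal F$-edge is the tail of an edge of $B\cap O$. Hence
$$\mathbb EX_o\le(d+1)p_\uparrow.\tag{10}$$

Suppose $e\in O$ is intact. By (O), its $2\ell+1$ paths lie in $\mathcal F$. They merge into $e$, so $\sum_vX_v\ge2\ell$, where the sum is over the vertices $v$ whose forward $O$-path has $e$ among its first $\ell$ edges. Mass transport gives
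$$2\ell(d+1)\,\mathbb P(e\in O,\ e\text{ intact})\le\ell\,\mathbb EX_o .$$
With (10), this yields $p_\uparrow\le p_1+p_\uparrow/2$, and so $p_\uparrow\le2p_1$.

Now let $e$ be any intact edge. By (O), at most one of its chosen depth-$\ell$ edges is reversed. So two of them, $g_1$ and $g_2$, lie in $O$ and hence in $\mathcal F$. The path in $T$ joining their tails is oriented, and both of its end edges point inwards. No vertex has two outgoing edges, so the whole path points towards a single interior vertex $v$. This vertex has $X_v\ge1$ and lies within distance $\ell$ of $e$. Therefore
$$\mathbb P(e\text{ intact})\le C\,\mathbb EX_o\le Cp_1 .$$
Thus $p_B\le Cp_1$. Together with (9), and with $a_0$ small, this gives $p_B\le Cp_0$, which is (8).

**Step 5: conclusion.** We bound $|D_e-(\hat J_nD)_e|$ in three cases.

* If $\mathcal G_e$ fails, it is at most $C^n$.
* Suppose $\mathcal G_e$ holds and $|D|\le\varepsilon^{3/4}$ on all descendants at depths $0,\dots,n$. Iterating (4) gives the bound $C^n\varepsilon^{3/2}$.
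* Otherwise $\mathcal G_e$ holds and all these descendants lie within $S$. Then (7) gives the bound
$$2(\hat K_n^S|D|)_e+C_0\sum_{j<n}(\hat K_j^S1_{B'})_e+C^n\varepsilon^2 .$$

We have $\mathbb P(e\in B')\le d\,p_B$ and $\sum_j\beta_j\le C\Lambda$. So (5) and (8) give
$$\|D-\hat J_nD\|\le C^n\varepsilon^{3/2}+C\Lambda\beta_n\varepsilon=o(\varepsilon).$$
Subtracting the conditional expectation given $Y$ is an $L^2$ contraction that commutes with $\hat J_n$. Hence $\|\xi-\hat J_n\xi\|=o(\varepsilon)$. By (6), $\|\xi\|=o(\varepsilon)$, which contradicts (A). ∎

## 4. Above the threshold

Suppose that $M_s$ is reconstructible for some $s<1$. We prove that $\mu_M\notin\mathcal W$.

### 4.1 Stability at a generic noise level

For the $M_s$-chain, put $\Phi(s)=\mathbb E|m_e|^2$. Let $t=(1-\theta)s$. An $M_t$-chain on $T_e$ can be built from an $M_s$-chain as follows. Mark the vertices independently with probability $\theta$. At the first marked vertex on each descending path, restart with an independent stationary $M_t$-chain.

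Thus the depth-$R$ observations for $M_t$ can be simulated from those for $M_s$. It follows that reconstructibility is monotone in $s\in[0,1]$ and that $\Phi$ is nondecreasing. Monotone functions are differentiable almost everywhere. We may therefore fix $s\in(0,1)$ such that $N=M_s$ is reconstructible and $\Phi'(s)$ exists and is finite. Write $\Psi=\Psi_N$.

Let $\mathsf L$ be the law of $m_e$ under $\mu_N$. By Bayes' rule, the law of $m_e$ given that the head of $e$ has spin $a$ is $\mathsf L_a(dy)=y(a)\mathsf L(dy)$. All messages satisfy $1-s\le y(a)\le1/\min\pi$.

Let $\mathcal K$ be the convex hull of $\operatorname{supp}\mathsf L$, and put $\mathcal V=\operatorname{span}(\mathcal K-\mathbf 1)$. The mean of $\mathsf L$ is $\mathbf 1$, and its covariance is nondegenerate on $\mathcal V$.

The joint law of the $d$ child messages is equivalent to $\mathsf L^{\otimes d}$. So $\Psi$ maps $(\operatorname{supp}\mathsf L)^d$ into $\operatorname{supp}\mathsf L$. In each variable separately, $\Psi$ maps segments into segments. Hence $\Psi(\mathcal K^d)\subset\mathcal K$, and the partial derivatives of $\Psi$ on $\mathcal K^d$ preserve $\mathcal V$.

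Consider a descending path $e_0\succ\dots\succ e_L$. Its *side messages* are the messages on those children of $e_0,\dots,e_{L-1}$ that are not on the path. With these fixed, the recursion defines a map $\Gamma:\mathcal K\to\mathcal K$ from the message at $e_L$ to the message at $e_0$. Put
$$\tau_L=\sup_{y\in\mathcal K}\|\Gamma'(y)|_{\mathcal V}\| .$$
By (2), $\tau_L\le C\kappa^L$.

**Lemma 6.** Under $\mu_N$, we have $\sum_{L\ge1}d^L\,\mathbb E\tau_L^2<\infty$.

*Proof.* In the marking construction, let $Z$ be the set of marked vertices at depth at most $j$. For $R>j$, compute $m_e^{R,Z}$ by replacing the messages sent by vertices of $Z$ with $\mathbf 1$. This is the conditional expectation of $m_e^R$ given $Z$ and the depth-$R$ spins not below $Z$. Those data suffice to simulate the $M_t$-observations. Apply Jensen's inequality and orthogonality, and let $R\to\infty$. This gives
$$\Phi(s)-\Phi((1-\theta)s)\ge\mathbb E|m_e-m_e^Z|^2 .$$
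Keep only the event $|Z|=1$, divide by $\theta$, and let $\theta\to0$ and then $j\to\infty$. We obtain
$$\sum_{L\ge1}d^L\,\mathbb E|\Gamma(m_{e_L})-\Gamma(\mathbf 1)|^2\le s\Phi'(s).\tag{11}$$

Now $\Gamma(y)=Py/\pi(Py)$ for a positive matrix $P$ determined by the side messages. Define the linear maps
$$l(y)=\frac{\pi(Py)}{\pi(P\mathbf 1)},\qquad Qy=\frac{Py}{\pi(P\mathbf 1)}-l(y)\Gamma(\mathbf 1).$$
Then $\Gamma(y)-\Gamma(\mathbf 1)=Q(y-\mathbf 1)/l(y)$. The number $l(y)$ is a weighted average of the coordinates of $y$, so it is bounded above and below on $\mathcal K$, uniformly in $P$. Differentiating gives $\tau_L\le C\|Q|_{\mathcal V}\|$.

Given the side messages, the law of $m_{e_L}$ is a mixture of the laws $\mathsf L_a$, so it dominates $(1-s)\mathsf L$. Nondegeneracy of the covariance now gives
$$\mathbb E\big[|\Gamma(m_{e_L})-\Gamma(\mathbf 1)|^2\ \big|\ \text{side messages}\big]\ge C^{-1}\|Q|_{\mathcal V}\|^2 .$$
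Combining this with (11) proves the lemma. ∎

### 4.2 Noisy messages as a factor of the original chain

From now on let $\sigma\sim\mu_M$. Independently, declare each vertex *open* with probability $s$, and call this configuration $\omega$. Also give each vertex $u$ an independent label $\zeta_u=(\zeta_u^R)_{R\ge0}$, distributed as the sequence $(m_e^R)_{R\ge0}$ under $\mu_N$. Write $\zeta_u^\infty$ for its limit.

For $e=(u,v)$, define $m_e^R$ by (1) when $u$ is open, and set $m_e^R=\zeta_u^R$ when $u$ is closed.

Given $\sigma_v$, this sequence has the same law as under $\mu_N$. Indeed, at the first closed vertex $x$ on each descending path, replace the spins from $x$ downwards by an independent stationary $N$-chain generating $\zeta_x$. Since $N=sM+(1-s)\Pi$, the result is an $N$-chain, and the $m_e^R$ are its messages.

So the limits $m_e\in\mathcal K$ exist almost surely, and
$$m_e=\begin{cases}\Psi(m_f:f\prec e),&u\text{ open},\\ \zeta_u^\infty,&u\text{ closed}.\end{cases}\tag{12}$$
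The spins no longer appear in this recursion. Nevertheless,
$$v_*:=\mathbb E\big|m_e-\mathbb E[m_e\mid\omega,\zeta]\big|^2>0.\tag{13}$$
Otherwise $m_e$ would be independent of $\sigma_v$, which would give $\mathbb E\,m_e(\sigma_v)=1$. But $\mathbb E\,m_e(\sigma_v)=\int\pi(y^2)\,\mathsf L(dy)>1$, because $N$ is reconstructible.

The message $m_e$ depends only on the spins and labels in $T_e$. Hence, given $\sigma$ and $\omega$ on a finite subtree, the messages entering that subtree are independent, and one entering a vertex $x$ has law $\mathsf L_{\sigma_x}$.

If $u$ is open, let $J(e,f)$ be the partial derivative of $\Psi$ in the variable $m_f$, evaluated at the child messages and restricted to $\mathcal V$. If $u$ is closed, let $J(e,f)=0$.

**Lemma 7.** There are $\gamma,c>0$ and constants $C_k$ such that $\mathbb E\chi_j(e)^k\le C_k\exp(-2cjk)$ for all $j\ge0$ and $k\ge1$.

*Proof.* A *block* is a path $e_0\succ\dots\succ e_L$. Its *interior* consists of the tails of $e_0,\dots,e_{L-1}$. Give it the weight
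$$X=\big(\tau_L1_{\{\text{interior is open}\}}+\iota\big)^2 .$$
Since $sM\le N$ entrywise, the mean of $\tau_L^21_{\{\text{interior is open}\}}$ is at most the mean of $\tau_L^2$ under $\mu_N$. Conditioning on one spin costs at most a factor $1/\min\pi$. By Lemma 6 and the bound $\tau_L\le C\kappa^L$, we can choose $L$ large and then $\iota>0$ small so that
$$X\le\tfrac14,\qquad\mathbb E[X\mid\sigma_x]\le\tfrac14d^{-L}\quad\text{for every interior vertex }x.\tag{14}$$
By the chain rule and continuity, we can then choose $\gamma>0$ so that $K_L(e_0,e_L)^2\le X$ always holds.

Each of the two sums in $\chi_j(e)$ runs over the paths leading away from $e$ on one side. Cut these paths into $i=\lfloor j/L\rfloor$ blocks, starting from $e$. Up to a constant factor for the leftover steps, each sum is at most
$$\Sigma=\sum_{\text{paths of }i\text{ blocks}}\ \prod_{\text{blocks}}X .$$
The blocks form a tree with branching number $d^L$.

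Expand $\Sigma^k$ as a sum over $k$-tuples of paths, and consider a tuple that uses $b$ distinct blocks. Call one of these blocks *isolated* if the tuple uses none of its siblings. A tree with at most $k$ leaves has at most $2k$ nodes with a sibling. So at least $b-2k$ blocks are isolated.

The isolated blocks have disjoint interiors, and their side messages enter from outside the union of the paths. Given the spins on that union, their weights are therefore independent. The conditional mean of each depends only on the spins in its own interior.

Bound all other factors, including repetitions, by $1/4$. Then integrate the isolated blocks one at a time, farthest from $e$ first, using the Markov property and (14). The tuple contributes at most $4^{-ki}d^{-L(b-2k)}$.

Finally, the sum of $d^{-Lb}$ over all tuples is at most $(ki+1)^k$. To see this, add the paths one at a time. A new path has at most $ki+1$ choices for where it leaves the earlier ones, and then at most $d^{Lh}$ continuations if it adds $h$ new blocks. Thus
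$$\mathbb E\Sigma^k\le d^{2kL}(ki+1)^k4^{-ki}\le C_k2^{-ki},$$
which proves the lemma. ∎

### 4.3 Interpolating between replicas

Suppose that $\mu_M\in\mathcal W$. Take an FIID $\tilde\sigma$ with law close to $\mu_M$, built from labels $U$ independent of $(\omega,\zeta)$. Compute the messages $m_e^R$ of §4.2 from $(\tilde\sigma,\omega,\zeta)$, and let $\tilde m_e$ be the nearest point of $\mathcal K$ to $m_e^R$. Define $J$ from $\tilde m$ and $\omega$ as above. Both $\tilde m$ and $J$ are factors of $Y=(U,\omega,\zeta)$.

For fixed $R$, each message depends on finitely many spins, whose law converges in total variation as the law of $\tilde\sigma$ tends to $\mu_M$. Take this limit first, and then let $R\to\infty$. Using (12), (13) and Lemma 7, for any given $\varepsilon>0$ we can arrange all of the following.

1. The field $\tilde m$ satisfies (12) at $e$ up to an error of at most $\varepsilon^2$, with probability at least $1-\varepsilon^{10}/2$.
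2. Condition (C) holds with constants $2C_k$. It involves only finitely many bounded continuous functions of finitely many messages and states of $\omega$.
3. $\mathbb E|\tilde m_e-\mathbb E[\tilde m_e\mid\omega,\zeta]|^2\ge v_*/2$.

Using new labels $Y'$, keep each $U_x$ with probability $\rho$ and resample it otherwise. Leave $\omega$ and $\zeta$ unchanged. Let $\tilde m'$ be the resulting replica, and put
$$D_e=\tilde m'_e-\tilde m_e\in\mathcal V,\qquad x_e=d_H(\tilde m_e,\tilde m'_e).$$
Property 1, Taylor's theorem on $\mathcal K^d$ and (2) give (B). The constant $C_0$ does not depend on the approximation or on $\rho$.

Take the Hoeffding decomposition of $\tilde m_e$ in $U$, conditionally on $(\omega,\zeta)$. Let $w_I$ be the mean square of its $I$-component. Then
$$\|D\|^2=2\sum_I(1-\rho^{|I|})w_I,\qquad\|D-\mathbb E[D\mid Y]\|^2=\sum_I(1-\rho^{2|I|})w_I\ge\tfrac12\|D\|^2 .$$
So $\|D\|$ is continuous in $\rho$. It vanishes at $\rho=1$, and by property 3 it is at least $\sqrt{v_*}$ at $\rho=0$.

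Fix $\varepsilon<\min(\varepsilon_0,\sqrt{v_*})$, then the approximation, and then $\rho$ with $\|D\|=\varepsilon$. Conditions (A)–(C) all hold, contradicting Proposition 5. Hence $\mu_M\notin\mathcal W$. ∎

## 5. Below the threshold

Assume now that $M_s$ is non-reconstructible for all $s<1$. Write $\mu_s=\mu_{M_s}$, and let $p_s(a,b)=\pi(a)M_s(a,b)$ be its edge law.

Let $\lambda_s=s\lambda_1$ be the norm of $M_s$ on the mean-zero functions in $L^2(\pi)$. The Kesten–Stigum theorem [13] says that $d\lambda_s^2>1$ implies reconstructibility. So $d\lambda_1^2\le1$, and
$$d\lambda_s^2<1\qquad\text{for all }s<1.\tag{15}$$

### 5.1 Entropy of local algorithms

For an invariant law $\nu$ on $A^T$, let $p(\nu)$ be its edge law. For a symmetric law $p$ on $A^2$ with marginal $\bar p$, put
$$F(p)=\tfrac{d+1}2H(p)-d\,H(\bar p).$$

We use the standard first-moment count (see [2]). In the $(d+1)$-regular configuration model on $n$ vertices, the expected number of spin configurations with empirical directed-edge law $p$ is at most $n^{O(1)}\exp(nF(p))$. There are only polynomially many empirical laws. By Markov's inequality, we can fix simple $(d+1)$-regular graphs $G_n$, for large even $n$, with two properties:

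* They have $o(n)$ cycles of each fixed length.
* For every $p$, at most $n^{C}\exp(nF(p))$ configurations have empirical edge law $p$.

Run a finite-radius factor on $G_n$, outputting a fixed symbol wherever the relevant ball is not a tree. Let $h$ be the $\liminf$ of the entropy of the output divided by $n$, and let $\nu$ be the law of the factor on $T$. Let $\mathcal C$ be the closure of the set of all pairs $(\nu,h)$ obtained in this way. It is compact.

By finite dependence, the empirical edge law of the output concentrates at $p(\nu)$. The counting bound therefore gives
$$\nu\in\mathcal W\quad\text{and}\quad h\le F(p(\nu))\qquad\text{for all }(\nu,h)\in\mathcal C.\tag{16}$$

For a symmetric $\varphi:A^2\to\mathbb R$, "Gibbs for $\varphi$" refers to the weights $\exp\sum_{uv}\varphi(\sigma_u,\sigma_v)$. The Markov chain with a positive edge law $p$ is Gibbs for
$$\varphi_p(a,b)=\log p(a,b)-\tfrac d{d+1}\log\big(\bar p(a)\bar p(b)\big).$$
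Along symmetric probability laws, the gradient of $F$ at $p$ is $-\frac{d+1}2\varphi_p$.

Using the Euclidean norm on $\mathbb R^{A\times A}$, define on $\mathcal C$
$$\Xi_t(\nu,h)=F(p)-h+\tfrac{d+1}4|p-p_t|^2,\qquad p=p(\nu).$$
This function is continuous, and it is nonnegative by (16).

**Lemma 8.** Suppose $(\nu,h)$ minimises $\Xi_t$ among the points of $\mathcal C$ whose first coordinate is near $\nu$, and that $p=p(\nu)$ is positive. Then $\nu$ is Gibbs for $\varphi=\varphi_p-(p-p_t)$.

*Proof.* Let $\mathsf g_v$ be the conditional law that $\varphi$ prescribes at $v$ given the neighbouring spins. For $R\ge1$, put
$$g_R(\nu)=\mathbb E_\nu\,\mathrm{KL}\big(\nu(\sigma_o\in\cdot\mid\sigma_{B_R(o)\setminus\{o\}})\,\big\|\,\mathsf g_o\big),$$
where $B_R(o)$ is the ball of radius $R$. This is continuous in $\nu$. If it vanishes for every $R$, then $\nu$ has the prescribed single-site conditional laws, and so is Gibbs.

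Mark vertices independently with probability $\theta$. Let $Z$ be the set of marked vertices with no other mark within distance $R$. Its density is $\theta+O(\theta^2)$. Resample the spins in $Z$ independently from the laws $\mathsf g_v$, and call the result $\sigma'$. This operation turns finite-radius factors into finite-radius factors.

On $G_n$, write $\mathcal H(\sigma)=\sum_{uv}\varphi(\sigma_u,\sigma_v)$. For a fixed set $Z$,
$$\begin{aligned}H(\sigma')+\mathbb E\mathcal H(\sigma')-H(\sigma)-\mathbb E\mathcal H(\sigma)&=\mathbb E\,\mathrm{KL}\Big(\mathrm{Law}(\sigma_Z\mid\sigma_{Z^c})\,\Big\|\bigotimes_{v\in Z}\mathsf g_v\Big)\\&\ge\sum_{v\in Z}\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(\sigma_v\mid\sigma_{B_R(v)\setminus\{v\}})\,\big\|\,\mathsf g_v\big).\end{aligned}$$
The inequality uses superadditivity of relative entropy with respect to a product measure, followed by convexity. Averaging over $Z$ can only increase the entropy of $\sigma'$. Vertices whose relevant balls are not trees contribute $o(n)$.

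Let $n\to\infty$, and then pass to the limit along finite-radius factors converging to $(\nu,h)$. We obtain $(\nu',h')\in\mathcal C$, where $\nu'$ is $\nu$ after resampling, such that
$$h'-h+\tfrac{d+1}2\langle\varphi,p(\nu')-p\rangle\ge\theta g_R(\nu)-O(\theta^2).$$
As $\theta\to0$, we have $\nu'\to\nu$ and $|p(\nu')-p|=O(\theta)$. The gradient of $\Xi_t$ in $p$ is $-\frac{d+1}2\varphi$. Therefore
$$\Xi_t(\nu',h')\le\Xi_t(\nu,h)-\theta g_R(\nu)+O(\theta^2).$$
Minimality forces $g_R(\nu)=0$. ∎

### 5.2 Rigidity near a non-reconstructible chain

**Lemma 9.** Fix $s<1$. If $\nu\in\mathcal W$ is close enough to $\mu_s$, and is Gibbs for some $\varphi$ close enough to $\varphi_{p_s}$, then $\nu$ is a Markov chain.

*Proof.* Put
$$\psi(a,b)=\exp(\varphi(a,b))\,(\pi(a)\pi(b))^{-1/(d+1)},\qquad N(a,b)=\psi(a,b)\pi(b).$$
Then $N$ is positive and depends continuously on $\varphi$. It equals $M_s$ when $\varphi=\varphi_{p_s}$. Define messages by (1).

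For $e=(u,v)$, let $q^R$ be the conditional law under $\nu$ of $(\sigma_u,\sigma_v)$, given the spins at distance more than $R$ from $\{u,v\}$. The Gibbs property gives
$$q^R(a,b)\propto\pi(a)\psi(a,b)\pi(b)\prod_{f\prec(u,v)}m_f^R(a)\prod_{f\prec(v,u)}m_f^R(b).$$
Fixing $b$ recovers the first product up to a scalar. So $m_e^{R+1}$ is a continuous function of $(q^R,\varphi)$, and this function equals $\mathbf 1$ at $(p_s,\varphi_{p_s})$.

The backward martingale $q^R$ converges to a limit $q^\infty$. As in [12], the messages therefore converge, and their limits satisfy $m_e=\Psi_N(m_f:f\prec e)$.

By Jensen's inequality, $\mathbb E|q^\infty-p_s|\le\mathbb E|q^R-p_s|$. For fixed $R$, the right side is continuous in $(\nu,\varphi)$. At $(\mu_s,\varphi_{p_s})$ it tends to zero as $R\to\infty$, by non-reconstruction. So $\|m-\mathbf 1\|$ is as small as we wish when $(\nu,\varphi)$ is close enough to $(\mu_s,\varphi_{p_s})$.

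Suppose that $\varepsilon_*=\|m-\mathbb Em\|$ is positive. Let $\tilde m=m^R(\tilde\sigma)$, where $R$ is large and $\tilde\sigma$ is an FIID with law close to $\nu$. Put
$$\bar m=\mathbb E\tilde m_e,\qquad D_e=\tilde m_e-\bar m,\qquad x_e=d_H(\tilde m_e,\bar m),\qquad\varepsilon=\|D\| .$$
As in §4.3, we can make $\varepsilon$ arbitrarily close to $\varepsilon_*$ and $\bar m$ arbitrarily close to $\mathbb Em_e$. We can also make the error in the recursion for $\tilde m$ arbitrarily small in $L^1$.

Take $Y$ trivial, and let $J=\partial_1\Psi_N(\bar m,\dots,\bar m)$ act on mean-zero functions. Expanding the recursion around $\bar m$ and taking expectations gives
$$|\Psi_N(\bar m,\dots,\bar m)-\bar m|\le C\varepsilon^2 .$$
Taylor's theorem and (2) now give (B), and (A) is immediate.

When $N=M_s$ and $\bar m=\mathbf 1$, we have $J=M_s$. By (15), choose $\gamma>0$ with $d(\lambda_s+2\gamma)^2<1$. In small enough neighbourhoods, $\|J\|\le\lambda_s+\gamma$. Hence
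$$\chi_j\le2\big(d(\lambda_s+2\gamma)^2\big)^j,$$
which gives (C).

All these constants are uniform over the neighbourhoods. Shrinking the neighbourhoods until $\varepsilon_*<\varepsilon_0$ contradicts Proposition 5.

So the messages are deterministic. On every finite subtree, $\nu$ is then given by nearest-neighbour weights with deterministic boundary fields. Thus $\nu$ is a Markov chain. ∎

### 5.3 Continuation

Let
$$\mathcal I=\{s\in[0,1):(\mu_s,F(p_s))\in\mathcal C\}.$$
This set is closed in $[0,1)$. It contains $0$, because IID spins have entropy $H(\pi)=F(p_0)$ per vertex. We show that it is open.

Let $s\in\mathcal I$. Choose a closed neighbourhood $\mathcal U$ of $\mu_s$ so small that, for $\nu\in\mathcal U$ and $t$ near $s$, the edge law $p=p(\nu)$ is positive and the pair $\big(\nu,\varphi_p-(p-p_t)\big)$ lies in the neighbourhoods of Lemma 9. Let $(\nu_t,h_t)$ minimise $\Xi_t$ over the compact set $\{(\nu,h)\in\mathcal C:\nu\in\mathcal U\}$.

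*The minimisers are interior.* We have $\Xi_t(\nu_t,h_t)\le\Xi_t(\mu_s,F(p_s))$, which tends to $0$ as $t\to s$. So any limit point $(\nu,h)$ is a zero of $\Xi_s$. It is therefore a global minimiser, and $p(\nu)=p_s$. By Lemmas 8 and 9, $\nu$ is a Markov chain, and hence $\nu=\mu_s$. Thus $\nu_t$ lies in the interior of $\mathcal U$ for $t$ near $s$.

*The minimiser is $\mu_t$.* For such $t$, put $p=p(\nu_t)$ and $g=p-p_t$. By Lemma 8, $\nu_t$ is Gibbs for $\varphi_p-g$. By Lemma 9 it is a Markov chain, so it is also Gibbs for $\varphi_p$.

Compare the two conditional laws at a vertex whose neighbours all have spin $b$. This shows that $g(a,b)$ does not depend on $a$. Since $g$ is symmetric and sums to zero, $g=0$. Therefore $\nu_t=\mu_t$.

*No entropy is lost.* Put $\Delta(t)=F(p_t)-h_t$. Testing $\Xi_t$ at $(\mu_{t'},h_{t'})$ gives
$$\Delta(t)\le\Delta(t')+C(t-t')^2$$
for all $t,t'$ near $s$. So $\Delta$ is constant near $s$, and its value is $\Delta(s)=0$. This proves that $\mathcal I$ is open.

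Hence $\mathcal I=[0,1)$. By (16), $\mu_s\in\mathcal W$ for all $s<1$. Since $\mathcal W$ is closed, $\mu_M\in\mathcal W$. This completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* If $M$ is the Potts matrix with parameter $\lambda$, then $M_s$ is the Potts matrix with parameter $s\lambda$. Apply Theorem 1 and the monotonicity from §4.1. ∎

*Proof of Corollary 3.* Let $M$ be a reconstructible hard-core matrix with parameter $z$, and let $M'$ have parameter $z'>z$. We claim that $M'_s$ is reconstructible for all $s\le1$ close enough to $1$.

A pair of laws $(P,Q)$ *dominates* $(P',Q')$ if a single Markov kernel maps $P$ to $P'$ and $Q$ to $Q'$. By Blackwell's criterion [5], this holds if and only if
$$\int(dP-t\,dQ)_+\ge\int(dP'-t\,dQ')_+\qquad\text{for all }t\ge0 .$$

Let $W^R=(W_0^R,W_1^R)$ be the laws of the depth-$R$ spins of the $M$-chain on the $d$-ary tree, given the root spin. Then $W^{R+1}=(MW^R)^{\otimes d}$. In particular, for $R\ge1$,
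$$dW_1^R/dW_0^R\le H_*:=(1-z)^{-d}.$$
Put $g=dW_1^R/dW_0^R-1$ and $r_i=M'_s(i,1)$. The Blackwell integrals for $M'_sW^R$ and $MW^R$ are, respectively,
$$\int\big(1-t+(r_0-tr_1)g\big)_+\,dW_0^R\qquad\text{and}\qquad\int(1-t+zg)_+\,dW_0^R .$$
The second vanishes for $t>H_*$. For $t\le H_*$ and $s$ close to $1$, we have $r_0-tr_1\ge z$. Since $g$ has mean zero, the convex function $\theta\mapsto\int(1-t+\theta g)_+\,dW_0^R$ is nondecreasing for $\theta\ge0$. So $M'_sW^R$ dominates $MW^R$ for every $R\ge1$.

Domination is preserved by taking tensor powers and by applying $M'_s$ to both pairs. By induction, the depth-$R$ pair for $M'_s$ dominates $W^{R+1}$. The base case $R=0$ holds because the root spin is then observed. This proves the claim.

By the claim and Theorem 1, no chain with parameter greater than $z_c$ lies in $\mathcal W$. The claim with $s=1$ shows that every parameter below $z_c$ is non-reconstructible. By monotonicity in $s$ and Theorem 1, those chains lie in $\mathcal W$. Since $\mathcal W$ is closed, so does the chain at $z_c$. ∎
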